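# Node Multiway Cut in subexponential parameterized time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jacob, Bellitto, Defrain, and Pilipczuk (IPEC 2021) gave algorithms for Node Multiway Cut and other relatives of Feedback Vertex Set that are optimal under the Exponential Time Hypothesis. That hypothesis has now been reported false, and subexponential algorithms in the solution size $k$ have followed for Vertex Cover and Feedback Vertex Set. We obtain one for Node Multiway Cut, with any number of terminals.

- Node Multiway Cut and Edge Multiway Cut can be solved in randomized time $2^{k(\log\log k)^{O(1)}/\sqrt{\log k}}\cdot|G|^{O(1)}$. The previous exponential factors were $2^k$ and $1.84^k$.
- Every instance can be reduced, with success probability $2^{-O(k/\log k)}$, to one with $k\cdot 2^{(\log\log k)^{O(1)}}$ edges. This step does not use the refutation.
- The reduced instances can be solved by contracting tensor networks with $k(\log\log k)^{O(1)}$ wires, to which the algorithm behind the refutation applies.

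Naming the terminal that a vertex stays connected to costs about $\log k$ bits. Both steps are designed to pay this price for only a small fraction of the vertices.

## 1 Introduction

In Node Multiway Cut (NMwC) we are given a graph $G$, a set $T$ of terminals, and an integer $k$. We ask for at most $k$ non-terminals whose deletion separates the terminals from each other. Important separators [Mar06] and branching guided by linear programming [Gui11, CPPW13] were both developed on this problem. The fastest known algorithms run in time $2^k|G|^{O(1)}$ [CPPW13], and in time $1.84^k|G|^{O(1)}$ for the edge-deletion variant [CCF14].

Bergougnoux, Bonnet, Brettell, and Kwon [BBBK20] and Jacob, Bellitto, Defrain, and Pilipczuk [JBDP21] studied NMwC as a close relative of Feedback Vertex Set (FVS). They showed that $2^{\Theta(w\log w)}$ is the right dependence on the treewidth or clique-width $w$. This lower bound rests on the Exponential Time Hypothesis (ETH), as does the lower bound $2^{\Omega(k)}$ in the solution size.

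In October 2026, OpenAI [Ope26] and, independently, Anthropic reported subexponential algorithms for 3-SAT. The question of optimal running times is therefore open again. The first answers go in both directions.

- Vertex Cover, $d$-Hitting Set, FVS, and several graph modification problems inherit $2^{o(k)}|G|^{O(1)}$-time algorithms [KPS+26, Tsu26].
- For Connected Vertex Cover and Directed $k$-Path, a deterministic algorithm of this kind exists only if $\mathrm{FPT}=\mathrm{W}[1]$ [KPS+26, KK26].

We show that NMwC belongs to the first group.

**Theorem 1.1.** *Node Multiway Cut can be solved by a bounded-error randomized algorithm in time* $2^{k(\log\log k)^{O(1)}/\sqrt{\log k}}\cdot|G|^{O(1)}$.

The same bound follows for Edge Multiway Cut: take the line graph and join each terminal to its incident edges. Vertex Cover reduces to NMwC by attaching a pendant terminal to every vertex. So an exponent $k/(\log k)^{1/2+\varepsilon}$ would improve on the reported $2^{O(m/\sqrt{\log m})}$ bound for 3-SAT with $m$ clauses.

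The proof uses two results from 2026 preprints as black boxes: the mimicking networks of Eiben, Sharma, and Wahlström [ESW26], and the tensor contraction algorithm of [Ope26]. Both are stated in Section 2. We do not obtain a deterministic algorithm, and Subset Feedback Vertex Set remains open.

**Reducing to near-linear size.** A faster SAT algorithm helps directly when there is a linear kernel, but the kernel of [ESW26] has size $k^{O(\log k)}$. We get close to linear size by accepting a subexponentially small success probability.

**Theorem 1.2.** *There are a function $L=2^{(\log\log k)^{O(1)}}$ and a randomized algorithm, running in time $2^{k^{o(1)}}|G|^{O(1)}$, that maps an NMwC instance with budget $k$ to one with budget at most $k$ and at most $kL$ non-terminals, each of degree at most $L$. No-instances are mapped to no-instances. Yes-instances are mapped to yes-instances with probability $2^{-O(k/\log k)}$.*

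Suppose we reveal the component of the optimal solution that contains each of a few connected sets, and then apply the persistence of the LP relaxation. The key ingredient (Lemma 3.3) says that leaving out one revealed set at a time leaves only $O(k)$ unexplained boundary vertices in total. It follows that $k/\mathrm{polylog}\,k$ revealed sets suffice to predict the component of almost every other set, unless that set lies behind a small separator.

Persistence is due to Guillemot [Gui11]; see also [CPPW13, IWY16]. Lemma 3.3 resembles the isolating cuts lemma [LP20], and we use it through Clarkson's sampling argument [Cla95, GW01]. Replacing pieces with small boundary follows [BFL+16]. Guessing a short fingerprint of a solution is the idea of the container method, which [KKN26] uses in a similar setting.

**Solving the reduced instances.** Even in a sparse graph, the usual certificate of a multiway cut labels each vertex with a terminal, which takes too many bits.

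**Theorem 1.3.** *Instances of the form produced by Theorem 1.2 can be solved with bounded error in time* $2^{k(\log\log k)^{O(1)}/\sqrt{\log k}}$.

We compress the labeling into $k(\log\log k)^{O(1)}$ bits so that any single bit of any label is cheap to look up. Sparse parity checks then cancel all inconsistent labelings. The use of such checks, and the encoding of sparse selections by their indices, come from [Ope26]; Wu and Wang [WW26] apply them to counting feedback vertex sets.

Section 2 collects the tools. Section 3 proves Theorem 1.2, and Section 4 proves Theorems 1.3 and 1.1.

## 2 Preliminaries

For a vertex set $W$, we write $N(W)$ for the set of its neighbors outside $W$, and $N[W]=W\cup N(W)$. Logarithms are binary.

> **Node Multiway Cut**
> **Input:** A graph $G$, a set $T\subseteq V(G)$, and an integer $k$.
> **Parameter:** $k$.
> **Question:** Is there a *multiway cut*, that is, a set $X\subseteq V(G)\setminus T$ meeting all paths between distinct terminals, of size at most $k$?

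Throughout, $k$ is the budget of the original instance. We assume it is large, since otherwise [CPPW13] applies. Later instances have a budget $k'\le k$, and $n$ denotes their number of non-terminals. Between steps we discard isolated terminals, and we may assume that there are at least two terminals and that no two are adjacent.

A quantity is *modest* if it is at most $2^{(\log\log k)^{O(1)}}$. Modest quantities are $k^{o(1)}$, and they are closed under products and under $x\mapsto x^{O(\log x)}$.

A set $W$ of non-terminals is *dead* if $N(W)\subseteq N[t]$ for some terminal $t$. Deleting a dead set gives an equivalent instance, because paths through it can be rerouted through $t$. For the same reason, we may delete an edge between two neighbors of $t$.

**Partial labelings.** A *partial labeling* is a function $y$ on a set $Y\supseteq T$ that is injective on $T$ and gives equal labels to adjacent vertices of $Y$. For positive weights $w$ on the non-terminals, let
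$$\mathrm{cost}(y)=\sum_{v\notin Y}w(v)\cdot\min\{2,\,|y(N(v)\cap Y)|\}.$$
The following is the half-integrality theorem for the LP relaxation of NMwC, applied after identifying each label class of $y_0$ into a terminal.

**Theorem 2.1** ([GVY04]). *Given a partial labeling $y_0$ with domain $Y_0$, one can compute in polynomial time a minimum-cost extension $y$ of $y_0$, with domain $Y$, such that every component of $G[Y]$ meets $Y_0$.*

The instance $G/y$ is obtained as follows. Delete every vertex outside $Y$ that is adjacent to two different labels, and decrease the budget by one for each. Then identify each label class into a terminal. If $G/y$ is a yes-instance, then so is $G$. In $G/y$, every non-terminal has at most one terminal neighbor.

**Mimicking networks.** A *multicut* for a set of vertex pairs is a vertex set that meets every path joining one of the pairs. It may contain vertices of the pairs.

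**Theorem 2.2** ([ESW26]). *Given a graph $F$ and a set $A$ of $a\geq 2$ vertices, one can compute in polynomial time a graph $F'$ with $A\subseteq V(F')$ and $a^{O(\log a)}$ vertices such that, for every set of pairs from $A$, the minimum size of a multicut is the same in $F$ and $F'$.*

A *$\beta$-enclosure* is a set $W$ of non-terminals such that $N(W)$ consists of at most $\beta$ non-terminals. The next lemma is derived from Theorem 2.2 in the appendix.

**Lemma 2.3.** *There is a function $f$ with $\beta\le f(\beta)\le\beta^{O(\log\beta)}$ such that any $\beta$-enclosure $W$ can be replaced in polynomial time by at most $f(\beta)$ non-terminals, without changing the minimum size of a multiway cut. The replacement changes only $G[N[W]]$, keeps $N(W)$, and depends only on $G[N[W]]$ and $N(W)$.*

**Tensor contraction.** We use the following special case of Theorem D.1 of [Ope26], whose full statement is reproduced in [WW26]. The bipartite network in that statement has our functions on one side and an equality tensor for each variable on the other.

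**Theorem 2.4** ([Ope26]). *Let $\Phi_1,\dots,\Phi_J$, with $J\le N$, be functions of $O(N)$ Boolean variables, given by tables with entries in $\mathbb F_2[Z]/(Z^N)$. Suppose that each function depends on at most $N^{9/10}$ variables and each variable occurs in at most two functions. Then $\sum_x\prod_j\Phi_j(x)$ can be computed in time $2^{O(N/\sqrt{\log N})}$ times a polynomial in the input length.*

## 3 Reducing Node Multiway Cut to graphs of near-linear size

### 3.1 Closures and defects

Fix a yes-instance, and give its $i$-th non-terminal the weight $1+2^{-i}$. There is a unique multiway cut $X$ of minimum weight. It has minimum size, and $w(X)<k+1$.

The components of $G-X$ are called *regions*, and $\lambda(v)$ is the region of a vertex $v\notin X$. A set is *clean* if it avoids $X$. For a clean set $S\supseteq T$, the restriction $\lambda|_S$ is a partial labeling. We write $g(S)$ for its cost and $G/S$ for $G/(\lambda|_S)$. The vertices deleted in forming $G/S$ belong to $X$, so $G/S$ is a yes-instance.

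The function $g$ is submodular on clean supersets of $T$. Indeed, a non-terminal $v\notin X$ contributes $w(v)\big([N[v]\cap S\ne\emptyset]-[v\in S]\big)$, and a vertex of $X$ contributes a truncated coverage function.

**Lemma 3.1.** *Let $S_0\supseteq T$ be clean, and let $y$ be the labeling that Theorem 2.1 returns for $\lambda|_{S_0}$. Then its domain $Y$ is clean and $y=\lambda|_Y$.*

*Proof.* Let $X'$ consist of $X\setminus Y$ and all vertices $v\notin X\cup Y$ that have a neighbor $u\in Y$ with $y(u)\neq\lambda(v)$. Label $Y$ by $y$, and the other vertices outside $X'$ by $\lambda$. Adjacent vertices then have equal labels, so $X'$ is a multiway cut.

Let $y'$ be the restriction of $y$ to the vertices of $Y\setminus X$ on which it agrees with $\lambda$. We check, vertex by vertex, that
$$w(X')+\mathrm{cost}(y')\le w(X)+\mathrm{cost}(y).$$

- A vertex of $Y\cap X$ is not in $X'$ and sees at most one label of $y'$.
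- A vertex of $Y\setminus X$ is not in $X'$, and either is labeled by $y'$ or has no neighbor labeled by $y'$.
- A vertex outside $Y$ sees no more labels of $y'$ than of $y$. If it lies in $X'\setminus X$, it sees at most one label of $y'$ and strictly more labels of $y$.

Since $y'$ extends $\lambda|_{S_0}$, we have $\mathrm{cost}(y')\ge\mathrm{cost}(y)$. Hence $w(X')\le w(X)$, so $X'=X$ and $Y$ is clean. Every component of $G[Y]$ meets $S_0$, so $y=\lambda|_Y$. ∎

We call $Y$ the *closure* $\mathrm{cl}(S_0)$. It can be computed from the labels on $S_0$ alone, and it minimizes $g$ among the clean supersets of $S_0$. In particular, every closure $S$ satisfies
$$|N(S)|\le g(S)\le g(V(G)\setminus X)<2k+2.\tag{1}$$

Now fix a set $H$ of non-terminals, possibly empty, and put $\kappa=8k+8+|H|$.

**Definition 3.2.** Let $S\supseteq T$ be clean and let $R$ be a region. A vertex is *explained* by $(S,R)$ if it lies in $S$, has a neighbor in $S\cap R$, or has neighbors in $S$ from two different regions. For a connected set $Q\subseteq R$, the *defect* $d_S(Q)$ is the minimum, over sets $W$ with $Q\subseteq W\subseteq R$, of the number of unexplained vertices in $N(W)\cup(W\cap H)$.

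The defect cannot increase when $S$ grows, and it is zero if $Q\subseteq S$.

**Lemma 3.3.** *Let $S_0\supseteq T$ be clean, let $Q_1,\dots,Q_m$ be connected clean sets, and let $S_i=\mathrm{cl}(S_0\cup\bigcup_{j\ne i}Q_j)$. Then $\sum_i d_{S_i}(Q_i)\le\kappa$.*

*Proof.* Let $U_j$ be the set of vertices outside $X$ that lie in at least $j$ of the sets $S_i$, and put $U=U_{m-1}$. Let $\varphi=g(\mathrm{cl}(S_0\cup\bigcup_jQ_j))$.

We first show that $g(U)<4k+4$. For $m=1$ this follows from (1). Otherwise, $g(S_i)\le\varphi$ for all $i$. For $j\le m-1$, the set $U_j$ contains $S_0$ and every $Q_i$, so $g(U_j)\ge\varphi$. By submodularity,
$$m\varphi\ge\sum_{i=1}^m g(S_i)\ge\sum_{j=1}^m g(U_j)\ge(m-2)\varphi+g(U).$$
Thus $g(U)\le2\varphi<4k+4$.

Let $R_i$ be the region of $Q_i$, and use $W_i=U\cap R_i$ to bound its defect. An unexplained vertex of $W_i\cap H$ lies in $U\setminus S_i$, so each vertex of $H$ is counted in this way for at most one $i$.

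Every vertex of $N(W_i)$ lies in $N(U)$. Suppose that some $v$ is an unexplained vertex of $N(W_i)$ for three indices, say $i=1,2,3$. Choose a neighbor $u_i\in W_i$ of $v$. Then $u_i\notin S_i$, so $u_i\in S_j$ for all $j\ne i$. As $u_2,u_3\in S_1$ and $v$ is unexplained for index 1, we get $R_2=R_3$. But then $u_3\in S_2\cap R_2$ explains $v$ for index 2, a contradiction.

The sum of the defects is therefore at most $2|N(U)|+|H|\le\kappa$. ∎

**Lemma 3.4.** *Let $S_0\supseteq T$ be clean and let $\mathcal Q$ be a family of connected clean sets. Put each member into $\mathcal B$ independently with probability $p$, and let $S=\mathrm{cl}(S_0\cup\bigcup\mathcal B)$. Then $\mathbb E\sum_{Q\in\mathcal Q}d_S(Q)\le\kappa/p$.*

*Proof.* Members of $\mathcal B$ have defect zero. Let $\delta(Q)$ be the defect of $Q$ with respect to $\mathrm{cl}(S_0\cup\bigcup(\mathcal B\setminus\{Q\}))$. It is independent of the event $Q\in\mathcal B$. So the expectation equals $\frac{1-p}{p}\,\mathbb E\sum_{Q\in\mathcal B}\delta(Q)$, and Lemma 3.3 applies. ∎

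### 3.2 Predicting regions

We first kernelize as in [ESW26]. Computing $\mathrm{cl}(T)$ needs no knowledge of $X$, so we pass to $G/\mathrm{cl}(T)$ and reject if (1) fails. We then apply Theorem 2.2 to $G-T$ with $A=N(T)$ and reattach the terminals. From now on, $\log n=O(\log^2k)$. Put $P=\lceil\log k\rceil^7$.

A *safe step* is a randomized procedure with running time $2^{k^{o(1)}}$ that increases neither $n$ nor the budget, and never turns a no-instance into a yes-instance. On a yes-instance it returns, with probability $2^{-O(k/\log^3k)}$, a yes-instance with the stated properties. We reject whenever a guess gives an invalid labeling, a negative budget, or an output without these properties.

**Lemma 3.5.** *Let $\mathcal Q$ be a family of at most $n$ connected sets, and let $b\ge\kappa P/k$. By guessing $O(k/\log^3k)$ bits, one can compute the labeling of a closure $S$ such that $d_S(Q)\le b$ for every clean $Q\in\mathcal Q$.*

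*Proof.* Start with $S=\mathrm{cl}(T)$. Suppose that $M$ clean members have defect greater than $b$. We claim that adding at most $12\kappa/b$ of them to $S$ and taking the closure leaves at most $M/2$ such members.

This is clear if $M\le4\kappa/b$. Otherwise apply Lemma 3.4 to these members with $p=4\kappa/(bM)$. In expectation, $4\kappa/b$ members are sampled and at most $M/4$ keep a defect greater than $b$. The claim follows from Markov's inequality, as $\frac13+\frac12<1$.

After $O(\log n)$ repetitions no such member remains. We guess the added sets and, for each, a vertex naming its region (the terminal, if there is one). This takes $O((k/P)\log^2n)$ bits. ∎

We next express small defect in a way that does not refer to $X$. For a terminal $t$, a set $W$ of non-terminals is *$(t,b)$-narrow* if $N(W)$ contains no terminal other than $t$, and at most $b$ vertices of $N(W)\cup(W\cap H)$ lie outside $N[t]$. We call these vertices its *exceptions*. The terminal $t$ is *$b$-plausible* for $Q$ if some $(t,b)$-narrow set contains $Q$.

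To test this, try each set $Y$ of exceptions and take all vertices reachable from $Q$ while avoiding $(N[t]\cup Y)\setminus Q$. For modest $b$, this takes time $n^{O(b)}=2^{k^{o(1)}}$. Enclosures and dead sets containing $Q$ are found in the same way.

**Lemma 3.6.** *The following hold in $G/S$.*

1. *Let $Q$ be a connected subset of a region $R$ with $d_S(Q)\le b$. If $R$ meets $S$, then the terminal formed from $S\cap R$ is $b$-plausible for $Q\setminus S$. Otherwise every terminal is.*
2. *If two terminals are $b$-plausible for a set, then it lies in a $2b$-enclosure $W$ with $|N(W)\cup(W\cap H)|\le2b$.*

*Proof.* For the first claim, let $W$ attain the defect and consider $W\setminus S$. In $G/S$, each explained vertex of $N(W)\cup(W\cap H)$ has been deleted, has been merged into the terminal of $R$, or is adjacent to that terminal.

For the second claim, let $W$ be $(t,b)$-narrow and $W'$ be $(t',b)$-narrow, where $t\ne t'$. The sets $N[t]$ and $N[t']$ are disjoint, $W$ avoids $N[t']$, and $W'$ avoids $N[t]$. So $W\cap W'$ has no terminal neighbor, and each of its vertices in $H$ is an exception of $W$.

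Let $v\in N(W\cap W')$, say with $v\in N(W)$. If $v\notin N[t]$, it is an exception of $W$. Otherwise $v\in N(W')\setminus N[t']$, and it is an exception of $W'$. ∎

**Lemma 3.7.** *Let $H$ be a set of non-terminals such that $b=\lceil\kappa P/k\rceil$ is modest. A safe step produces an instance $(G',T')$ in which every non-terminal has at most one terminal neighbor. It also produces a set $Y_u$ of at most $2b$ vertices for each $u$ in the set $H'$ of surviving non-terminals of $H$, such that:*

1. *All but $2k+2$ components of $G-T-H$ have either disappeared, or are components of $G'-T'-H'$ with no terminal neighbor.*
2. *Let $\Pi$ be a path in $G'$ between distinct $u,u'\in H'$ whose interior avoids $H'\cup N[T']$. Then $\Pi-u$ meets $Y_u$, or $u$ and $u'$ have a common terminal neighbor.*

*Proof.* Apply Lemma 3.5 to the singletons of $H$. Compute in $G/S$ the $b$-plausible terminals of each surviving $u\in H$. Then make the following changes simultaneously.

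- If there is none, delete $u$ and decrease the budget.
- If there is exactly one, say $t$, add the edge $ut$. Let $W_u\ni u$ be $(t,b)$-narrow, and let $Y_u$ be its set of exceptions.
- If there are several, take $W_u\ni u$ from Lemma 3.6(2), and let $Y_u=N(W_u)\cup(W_u\cap H)$.

By Lemma 3.6(1), every deleted vertex lies in $X$, and every added edge has an end in $X$ or lies inside a region. So the step is safe. A vertex already adjacent to $t$ has no plausible terminal other than $t$, so it gains no second terminal neighbor.

A component of $G-T-H$ that avoids $N(S)$ is either contained in $S$ or disjoint from $N[S]$. With (1), this gives the first claim.

For the second, suppose that $\Pi-u$ avoids $Y_u$. Then the interior of $\Pi$ avoids $N(W_u)$, so it lies in $W_u$. Hence $u'\in N(W_u)\cup(W_u\cap H)$. Since $u'\notin Y_u$, the vertex $u$ has a unique plausible terminal $t$ and $u'\in N(t)$. ∎

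### 3.3 Algorithm

**Lemma 3.8.** *Let $\beta$ be modest, and suppose that $a$ vertices are covered by $M$ $\beta$-enclosures. In time $2^{k^{o(1)}}$ one can compute an equivalent instance in which $n$ is smaller by at least $(a-3Mf(\beta))/2$.*

*Proof.* As long as some $\beta$-enclosure has more than $2f(\beta)$ vertices, replace it using Lemma 2.3. Each replacement adds at most half as many vertices as it removes.

Let $A$ be one of the $M$ given enclosures. We claim that its surviving vertices can always be separated from $T$ by deleting at most $\beta$ non-terminals, possibly from $A$. To see that replacing $W$ preserves this, apply Lemma 2.3 to the instance in which $T$ is identified into one terminal and a second terminal is adjacent to $A\setminus W$.

At the end, the survivors of $A$ thus lie in $N[W]\cup Y$, where $Y$ is such a separator and $W$ is a $\beta$-enclosure with $N(W)\subseteq Y$. There are at most $2f(\beta)+\beta\le 3f(\beta)$ of them. So at least $a-3Mf(\beta)$ vertices were removed. ∎

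Fix the modest numbers
$$b_0=16P,\qquad \beta_0=2b_0,\qquad s=30f(\beta_0),\qquad s'=10\beta_0s.$$

**Lemma 3.9.** *For every modest $L_1$ there is a modest $L_2$ with the following property. Suppose that $n\ge kL_2$, and that we are given $H$ with $|H|\le kL_1$ such that at least $n/4$ vertices lie in components of $G-T-H$ of size less than $s$. Then a safe step decreases $n$ by at least $n/20$.*

*Proof.* Apply Lemma 3.7. Ignore its $2k+2$ exceptional components and the at most $2b|H|$ components that meet some $Y_u$. Let $C$ be one of the other surviving small components. Any two distinct vertices $u,u'\in N(C)$ satisfy $u'\in Y_u$ or have a common terminal neighbor.

If some terminal is adjacent to all of $N(C)$, then $C$ is dead and we delete it. Otherwise there are $u,u'\in N(C)$, possibly equal, with no common terminal neighbor. Then $u'\in Y_u\cup\{u\}$. No third vertex shares a terminal neighbor with both, so
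$$N(C)\subseteq\{u,u'\}\cup Y_u\cup Y_{u'}.$$

Grouping these components by the pair $(u,u')$ covers them by at most $(2b+1)|H|$ sets that are $(4b+2)$-enclosures. By Lemma 3.8, $n$ decreases in total by at least $(n/4-kL')/2$ for a modest $L'$. Take $L_2\ge7L'$. ∎

**Lemma 3.10.** *There is a modest $L_2$ such that, if $n\ge kL_2$, a safe step decreases $n$ by at least $n/20$.*

*Proof.* Take a maximal family of disjoint connected sets of size $s$ in $G-T$, and call them *parts*. The components of the rest of $G-T$ have fewer than $s$ vertices; call them *scraps*. While some scrap is adjacent to a part of size less than $s'$, add it to that part. In the end, every part has size less than $s'+s$, and every part adjacent to a scrap has size at least $s'$.

*Classifying the parts.* Apply Lemma 3.5 to the parts, with $H=\emptyset$ and $b=b_0$, to obtain $S$. Call a part $Q$ *enclosed* if $Q\setminus S$ lies in a $\beta_0$-enclosure of $G/S$. Call $Q$ *predicted* if exactly one terminal of $G/S$ is $b_0$-plausible for $Q\setminus S$. By Lemma 3.6, every clean part is enclosed or predicted, and the prediction of a clean part is its region.

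Sample each predicted part with probability $1/P$. Give the sampled parts their predicted labels, and let $S'$ be the closure of their union with $S$. At most $k$ parts meet $X$, so with probability at least $(1-1/P)^k$ none of those is sampled.

Independently, by Lemma 3.4, with probability at least $1/2$ all but $2\kappa P$ of the clean predicted parts have defect zero with respect to $S'$. For such a part $Q$, Lemma 3.6(1) shows that $Q\setminus S'$ lies in a dead set of $G/S'$. Call any part with this last property *absorbed*.

A part is *bad* if it is neither enclosed nor absorbed, or if it contains a vertex deleted in forming $G/S$ or $G/S'$. When the guesses succeed, there are at most $k+2\kappa P$ bad parts. Their union $H_0$ then has size at most $kL_1$ for a modest $L_1$. Choose $L_2$ large enough for Lemma 3.9, and so that $|H_0|\le n/4$ and $(2k+2)s\le n/20$.

Assign each scrap to an adjacent part that is not bad, if there is one. Let $V_1$ consist of the enclosed parts that are not bad, together with their scraps. Let $V_2$ consist of the remaining parts that are not bad, which are absorbed, together with their scraps. Let $V_3$ consist of the unassigned scraps. One of these three sets has at least $n/4$ vertices.

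*Case 1: $|V_1|\ge n/4$.* We work in $G/S$. Let $Q\subseteq V_1$ be a part, with enclosure $W_Q$. A scrap assigned to $Q$ that avoids $N(S)$ is contained in $S$, is contained in $W_Q$, or meets $N(W_Q)$.

Scraps of the last kind have at most $\beta_0s\le|Q|/10$ vertices in total. Over all parts, the scraps meeting $N(S)$ have at most $n/20$ vertices, by (1). Moreover, $3f(\beta_0)\le|Q|/10$. Passing to $G/S$ and applying Lemma 3.8 therefore decreases $n$ by at least
$$\tfrac12\big(\tfrac45|V_1|-n/20\big)\ge n/20.$$

*Case 2: $|V_2|\ge n/4$.* We pass to $G/S'$ and delete the dead sets of the parts in $V_2$. A scrap assigned to such a part that avoids $N(S')$ lies in $S'$ or in the dead set of that part. So $n$ decreases by at least $n/4-n/20$.

*Case 3: $|V_3|\ge n/4$.* The unassigned scraps are components of $G-T-H_0$. We apply Lemma 3.9 to the original instance and $H_0$. ∎

*Proof of Theorem 1.2.* After kernelizing, apply Lemma 3.10 until $n<kL_2$. This takes $O(\log^2k)$ safe steps.

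Then apply Lemma 3.7 with $H$ equal to the set of all non-terminals, and delete every edge between two neighbors of the same terminal. By Lemma 3.7(2), each non-terminal $u$ is now adjacent only to vertices of $Y_u$ and at most one terminal. So its degree is modest. All steps succeed with probability $2^{-O(k/\log k)}$. ∎

## 4 Node Multiway Cut in graphs of near-linear size

### 4.1 Sums over sets of messages

We first put Theorem 2.4 in a convenient form. Consider at most $k^{1.01}$ *agents* and a set of *messages*. Each message $\mu$ has one or two agents as endpoints and a positive integer length $|\mu|$. We assume that
$$\sum_\mu2^{-|\mu|}\le k.\tag{2}$$
The length of a set of messages is the sum of their lengths. By (2), the number of sets of length at most $x$ is at most
$$2^x\prod_\mu(1+2^{-|\mu|})\le2^xe^k.\tag{3}$$
There are at most $k2^j$ messages of length $j$, so the number of sets of length exactly $x$ is also at most $(4k)^x$.

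Let $\mathbb F$ be a field of characteristic two and size $k^{O(1)}$. Each agent $a$ has a function $\phi_a$, with values in $\mathbb F$, of the set $\mathcal M_a$ of selected messages incident with $a$.

**Lemma 4.1.** *Suppose that each $\phi_a$ vanishes on sets of length greater than $k^{0.02}$. Suppose also that the messages up to this length can be listed, and each $\phi_a$ evaluated, in time $2^{O(\sqrt k)}$. For $k\le\Lambda\le k^2$, the sum of $\prod_a\phi_a(\mathcal M_a)$ over all message sets $\mathcal M$ of length at most $\Lambda$ can be computed in time $2^{O(\Lambda/\sqrt{\log k})}$.*

*Proof.* Split the agents evenly into $J=\lceil k^{1/4}\rceil$ groups. For each pair $\{i,j\}$ of groups, allowing $i=j$, fix the length $x_{ij}$ of the set of selected messages between them. We need only consider choices with total at most $\Lambda$ and with $\sum_jx_{ij}\le k^{4/5}$ for every $i$. There are $2^{O(\sqrt k\log k)}$ choices, and we treat each separately.

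List the $N_{ij}$ possible sets for each pair, and index them by $\lceil\log N_{ij}\rceil$ Boolean variables. By (3), $\prod N_{ij}\le2^\Lambda e^k$, so there are $O(\Lambda)$ variables. Each group reads $O(k^{4/5}\log k)$ of them.

Let $\Phi_i$ be the product of the functions of the agents in group $i$, with value zero on unused indices. Its table has size $2^{O(k^{4/5}\log k)}$. Represent elements of $\mathbb F$ by polynomials over $\mathbb F_2$ of degree $O(\log k)$. A product of $J$ of them has degree less than $\Lambda$. So we can apply Theorem 2.4 with $N=\Lambda$ and reduce the result into $\mathbb F$. ∎

**Lemma 4.2.** *Let $m\ge\Gamma\ge2\lceil\log m\rceil$. One can sample a binary matrix $A$ with $m$ columns and $O(\Gamma\log(2m\log m/\Gamma))$ rows such that the following holds for any fixed set of at most $2^\Gamma$ nonzero vectors in $\mathbb F_2^m$. With probability $1-o(1)$, none of them lies in the kernel of $A$, and every column has $O(\log^2m)$ ones.*

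*Proof.* For $0\le i\le\log m$, let $\gamma_i=\min\{\Gamma,2^{i+1}\lceil\log m\rceil\}$. Take $4\gamma_i$ rows whose entries equal one independently with probability $2^{-i-1}$.

At most $2^{\gamma_i}$ of the given vectors have weight in $[2^i,2^{i+1})$. Each has odd inner product with such a row with probability at least $(1-e^{-1})/2>0.3$. So some vector in this range lies in the kernel with probability at most $2^{\gamma_i}\cdot0.7^{4\gamma_i}\le m^{-2}$.

Summing the $\gamma_i$ bounds the number of rows. Each column has expected weight $O(\log^2m)$, and the Chernoff bound finishes the proof. ∎

### 4.2 Succinct labelings

Consider an instance with at most $kL$ non-terminals, each of degree at most $L$, where $L\ge 2$ is a modest integer. By brute force, find a maximal family of disjoint subtrees of $G-T$ with exactly $L$ vertices and maximum degree at most three. Call them *clusters*; there are at most $k$. The components of the rest of $G-T$ are *connectors*. Clusters and connectors together are *blocks*.

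**Lemma 4.3.** *Every connector has at most $L^\alpha$ vertices, where $\alpha=\lceil\log L\rceil$.*

*Proof.* Consider a rooted tree with at most $L$ children per node, whose largest binary subtree containing the root has $x$ nodes. We show by induction that it has at most $x^\alpha$ nodes.

Let $x_1\ge x_2$ be the two largest corresponding values among the children of the root, taking zero for missing children. Then $x=1+x_1+x_2$, and the tree has at most
$$1+x_1^\alpha+(L-1)x_2^\alpha\le1+(x_1+x_2)^\alpha\le x^\alpha$$
nodes. For a spanning tree of a connector, $x<L$ by the maximality of the family. ∎

Give the terminals distinct nonzero names in $\{0,1\}^r$, where $r=2^h=O(\log k)$. Two blocks are adjacent if an edge joins them. Choose $\ell=(\log\log k)^{O(1)}$ so that $2^\ell$ bounds $r$, the size of every block, and the number of blocks adjacent to any block, and so that $2^\ell\geq L$.

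A *route* from a block is a walk of length $j\le r$ through adjacent blocks, together with a vertex of the last block. It takes $O((j+1)\ell)$ bits to write down.

Let $X$ be a set of non-terminals. The components obtained by deleting $X$ from the cluster trees are *fragments*. If $|X|\le k$, there are at most $3k$ fragments. A *description* consists of $X$ and one *record* for each fragment, of one of two kinds.

- A *direct record* specifies a label in $\{0,1\}^r$. It gives all $r$ bits, or says that the label is zero, or gives a route to a vertex and one of its terminal neighbors, whose name is the label.
- A *link* consists of a *level* in $\{0,\dots,h-1\}$ and a route.

A description is *valid* if every link leads to a vertex of a fragment that has a direct record or a link of higher level, and at most $h$ links lead to each fragment. Following at most $h$ links then gives each fragment a label, which its vertices inherit. Terminals are labeled by their names.

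Let $x,x'$ be cluster vertices or terminals, let $j\in\{1,\dots,r\}$, and let $C$ be the edge $xx'$ or a connector adjacent to both. The *conflict* $(x,x',j,C)$ *occurs* if all of the following *assertions* hold:

- $x\notin X$, and bit $j$ of its label is $0$;
- $x'\notin X$, and bit $j$ of its label is $1$;
- if $C$ is a connector, some path from $x$ to $x'$ has a nonempty interior contained in $C\setminus X$.

Assertions about terminals are constants. We drop the true ones, and we drop conflicts that contain a false one. Each remaining conflict has between one and three assertions, each concerning a single block. Each block is concerned by $2^{O(\ell)}$ conflicts, so there are $k2^{O(\ell)}$ conflicts in total.

Our messages will be pairs consisting of a block and a binary string $z$, with length $\ell+1+2|z|$. There are at most $k2^\ell$ blocks, so (2) holds.

The *state* of a block is its intersection with $X$, together with the records of its fragments. The *state messages* of a description encode the states of all clusters and of all connectors that meet $X$. Their total length is the *size* of the description.

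**Lemma 4.4.** *If no conflict occurs in a valid description, then $X$ is a multiway cut. Conversely, every multiway cut of size at most $k$ extends to a valid description in which no conflict occurs and whose size is at most some fixed $\Lambda_0=O(k\ell^2)$.*

*Proof.* Connectors are pairwise non-adjacent. So along a path of $G-X$, consecutive labeled vertices are joined by an edge or through a single connector. If no conflict occurs, they have equal labels. This proves the first claim.

For the converse, label each component $K$ of $G-T-X$ by the name of its adjacent terminal, or by zero if there is none. No conflict occurs under this labeling. It remains to encode it.

Suppose that $K$ contains $c\ge1$ fragments. Call two of them neighbors if they are joined in $K$ by an edge or through a connector. This gives a connected graph on the $c$ fragments. Some fragment $u_0$ has a direct record of $O(\ell)$ bits: either the label is zero, or a neighbor of the terminal lies in the block of a fragment or in an adjacent block.

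Traverse a spanning tree of this graph depth-first from $u_0$, and number the fragments $u_0,\dots,u_{c-1}$ in the order of their first visits. The traversal yields a walk of length at most $4c$ through blocks.

For $i>0$, let $2^j$ be the largest power of two dividing $i$.

- If $j\ge h$, give $u_i$ all $r$ bits. This happens at most $c/r$ times.
- If $j<h$, give $u_i$ a link of level $j$ to $u_{i-2^j}$, routed backwards along the traversal. If this walk is longer than $r$, give $u_i$ all $r$ bits instead.

The index $i-2^j$ is divisible by $2^{j+1}$, and each fragment receives at most one link per level. So the description is valid. For each $j$, the portions of the traversal used are disjoint. The records in $K$ therefore take $O(ch\ell)$ bits in total.

There are at most $3k$ fragments and $h\le\ell$. Listing $X$ and addressing the blocks adds $O(k\ell)$ to the size. ∎

### 4.3 Algorithm

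*Proof of Theorem 1.3.* Let $\Omega$ be the set of valid descriptions with $|X|\le k'$ and size at most $\Lambda_0$. We may assume $\Lambda_0\ge k$, so $|\Omega|\le2^{3\Lambda_0}$ by (3).

For $\omega\in\Omega$, let $v(\omega)\in\mathbb F_2^m$ indicate the conflicts that occur, padded with zeros so that $m\ge3\Lambda_0$. By Lemma 4.4, we have to decide whether $v(\omega)=0$ for some $\omega\in\Omega$.

Sample $A$ from Lemma 4.2 with $\Gamma=3\Lambda_0$. It has $O(k\ell^3)$ rows. With probability $1-o(1)$, its columns have weight $O(\log^2k)$, and $Av(\omega)=0$ is equivalent to $v(\omega)=0$ on $\Omega$. In characteristic two,
$$[Av(\omega)=0]=\prod_i\Big(1+\sum_{c:\,A_{ic}=1}v_c(\omega)\Big).\tag{4}$$
So the right side of (4) counts, modulo two, the ways for each row to choose either nothing or one conflict in its support that occurs.

*Messages.* The agents are the blocks and the rows of $A$. There are three kinds of messages.

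1. A *state message* has its block as its only endpoint.
2. For each row, each conflict in its support, and each assertion of that conflict, there is a *query* between the row and the block concerned. A block has $2^{O(\ell)}$ possible queries, so each can be encoded with length $O(\ell)$.
3. A *link message* names a fragment of a cluster, a link, and a set of *claims* from $\{1,\dots,r\}\times\{0,1\}$. The claim $(j,a)$ says that bit $j$ of the label is $a$. The second endpoint is the block where the route ends.

*Functions of the agents.* A row has value $1$ on the empty set and on the set of all its queries for a single conflict. It has value $0$ on all other sets.

A cluster requires exactly one state message. A connector requires either one state message encoding a nonempty state, or none, which stands for the empty state. Each block then performs the following checks.

- Every query about a path through a connector is true.
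- Every query about a cluster vertex concerns a vertex outside $X$. Its claim is attributed to the fragment of that vertex.
- The incoming link messages satisfy the two conditions of validity. Their claims are attributed to the fragments they lead to.
- Every claim attributed to a fragment with a direct record is true.
- The block sends exactly one link message for each of its fragments that has a link, and no others. That message carries the link and exactly the claims attributed to the fragment.

If a check fails, the value is zero. Otherwise, a connector without a state message has value $1$, and a block with state message $\mu$ has value
$$\xi_\mu\,Z_1^{\,|X\cap\text{block}|}\,Z_2^{\,|\mu|}.$$
Here $Z_1,Z_2$ are variables, and the $\xi_\mu$ are independent uniform elements of $\mathbb F$. We take $|\mathbb F|\geq k^3$. Every agent vanishes on sets longer than $2^{O(\ell)}$, so the hypotheses of Lemma 4.1 hold.

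*Correctness.* A set of messages with nonzero product determines a valid description and a choice for each row. Conversely, fix such a description and such choices. The link messages are then uniquely determined, by induction on the level. Every claim travels along the links to a direct record, where it is tested. So all checks pass exactly when all chosen conflicts occur.

For $\omega\in\Omega$, we bound the length of this message set. The state messages, and the link messages without their claims, contribute $O(\Lambda_0)$. The queries contribute $O(k\ell^4)$. There are $O(k\ell^3)$ claims, each carried by at most $h$ links at a cost of $O(\ell)$ per link. So the length is at most some $\Lambda=O(k\ell^5)$, whatever the rows choose.

The sum in Lemma 4.1 is a polynomial in $Z_1,Z_2$ of degree at most $\Lambda$ in each variable. We recover it by interpolation from $(\Lambda+1)^2$ evaluations. Add up its coefficients of degree at most $k'$ in $Z_1$ and at most $\Lambda_0$ in $Z_2$. By (4), the result is
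$$\sum_{\omega\in\Omega:\ Av(\omega)=0}\ \ \prod_{\mu\text{ a state message of }\omega}\xi_\mu.$$

Distinct descriptions give distinct monomials, of degree at most $k2^\ell$. The result is zero if the sum is empty. Otherwise, by the Schwartz–Zippel lemma, it is nonzero with probability $1-o(1)$. We accept if it is nonzero.

The running time is $2^{O(k\ell^5/\sqrt{\log k})}$, and $\ell=(\log\log k)^{O(1)}$. ∎

*Proof of Theorem 1.1.* Run the reduction of Theorem 1.2 independently $2^{O(k/\log k)}$ times. On a yes-instance, some output is a yes-instance with probability at least $0.9$. On a no-instance, none is.

Solve each output by Theorem 1.3, reducing the error to $2^{-k}$ by taking the majority of $O(k)$ runs. Accept if some output is accepted. The error probability is below $1/3$, and the running time is as claimed. ∎

## A Appendix

*Proof of Lemma 2.3.* Let $B=N(W)$ and $F=G[N[W]]$. If $B=\emptyset$, simply delete $W$. Otherwise, attach $|B|+3$ pendant vertices $z_1,z_2,\dots$ to each $z\in B$. Let $A$ be the set of all these pendant vertices, and call the resulting graph $F^+$. Theorem 2.2 gives a graph $F'$ with $\beta^{O(\log\beta)}$ vertices.

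*Locating $B$ in $F'$.* Fix $z\in B$, and consider all pairs from $A$ that contain some $z_i$. In $F^+$ their minimum multicut has size one. So some vertex $\hat z$ of $F'$ is a multicut for them.

Any two of the $z_i$ are connected in $F^+$, hence in $F'$. So each $z_i\ne\hat z$ lies in a component of $F'-\hat z$ that is adjacent to $\hat z$ and contains no other vertex of $A$. Call these components the *branches* of $z$; there are at least $|B|+2$ of them.

For distinct $z,z'\in B$, the union of their two sets of pairs needs a multicut of size two, so $\hat z\ne\hat z'$. We may therefore identify each $\hat z$ with $z$, and replace $F$ by $F'$ in $G$.

*Comparing $F$ and $F'$.* Let $B_0\subseteq B$, and let $\pi$ be a partition of $B\setminus B_0$. Call a vertex set *suitable* if it contains $B_0$ and meets every path between different classes of $\pi$. Consider the pairs $\{z_i,z_j\}$ with $z\in B_0$ and $i\ne j$, together with the pairs $\{z_i,z'_j\}$ with $z,z'$ in different classes.

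In both $F^+$ and $F'$, every suitable set is a multicut for these pairs. In particular $B$ is one. So a minimum multicut has at most $|B|$ vertices and misses at least two branches of each $z$, which makes it suitable. Hence suitable sets have the same minimum size in $F^+$ and $F'$. This is also their minimum size in $F$, since pendant vertices are never needed.

*Exchanging solutions.* Let $X$ be a multiway cut of $G$. Put $B_0=X\cap B$, and let $\pi$ be the partition of $B\setminus X$ by the components of $G-X$. Then $X\cap V(F)$ is suitable. Exchange it for a suitable set of $F'$ that is no larger.

Split any path that avoids the new set at its vertices in $B$. Each piece, whether inside or outside $F'$, joins vertices of the same component of $G-X$. So no such path joins distinct terminals. The same argument applies with $F$ and $F'$ exchanged. ∎

## References

[BBBK20] B. Bergougnoux, É. Bonnet, N. Brettell, and O. Kwon. Close relatives of Feedback Vertex Set without single-exponential algorithms parameterized by treewidth. *IPEC*, 2020.

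[BFL+16] H. L. Bodlaender, F. V. Fomin, D. Lokshtanov, E. Penninkx, S. Saurabh, and D. M. Thilikos. (Meta) Kernelization. *J. ACM*, 63(5), 2016.

[CCF14] Y. Cao, J. Chen, and J.-H. Fan. An $O^*(1.84^k)$ parameterized algorithm for the multiterminal cut problem. *Inf. Process. Lett.*, 114(4), 2014.

[Cla95] K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM*, 42(2), 1995.

[CPPW13] M. Cygan, M. Pilipczuk, M. Pilipczuk, and J. O. Wojtaszczyk. On multiway cut parameterized above lower bounds. *ACM Trans. Comput. Theory*, 5(1), 2013.

[ESW26] E. Eiben, R. Sharma, and M. Wahlström. Quasi-polynomial-sized vertex multicut-mimicking networks and kernelization for Vertex Multiway Cut. arXiv:2611.07880, 2026.

[Gui11] S. Guillemot. FPT algorithms for path-transversal and cycle-transversal problems. *Discrete Optim.*, 8(1), 2011.

[GVY04] N. Garg, V. V. Vazirani, and M. Yannakakis. Multiway cuts in node weighted graphs. *J. Algorithms*, 50(1), 2004.

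[GW01] B. Gärtner and E. Welzl. A simple sampling lemma: analysis and applications in geometric optimization. *Discrete Comput. Geom.*, 25(4), 2001.

[IWY16] Y. Iwata, M. Wahlström, and Y. Yoshida. Half-integrality, LP-branching, and FPT algorithms. *SIAM J. Comput.*, 45(4), 2016.

[JBDP21] H. Jacob, T. Bellitto, O. Defrain, and M. Pilipczuk. Close relatives (of Feedback Vertex Set), revisited. *IPEC*, 2021. arXiv:2106.16015.

[KK26] T. Koana and S. Kumabe. On problems exactly as hard as FPT = W[1]. arXiv:2612.10657, 2026.

[KKN26] T. Koana, S. Kumabe, and J. Nederlof. Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers. arXiv:2612.05927, 2026.

[KPS+26] M. Kundu, F. Panolan, S. Saurabh, J. Xue, and M. Zehavi. After ETH: Foundations of subexponential parameterized algorithms. arXiv:2612.03668, 2026.

[LP20] J. Li and D. Panigrahi. Deterministic min-cut in poly-logarithmic max-flows. *FOCS*, 2020.

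[Mar06] D. Marx. Parameterized graph separation problems. *Theor. Comput. Sci.*, 351(3), 2006.

[Ope26] OpenAI. The Exponential Time Hypothesis is false. Preprint, github.com/openai/math, October 2026.

[Tsu26] D. Tsur. Subexponential parameterized algorithms for graph modification problems. arXiv:2612.04656, 2026.

[WW26] M. Wu and M. Wang. Counting feedback vertex sets of all sizes in subexponential time, conditionally. arXiv:2611.02548, 2026.
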